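\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\uu}{\underline{u}}

\begin{document}

\title{Optimal convergence rates for stochastic exit time control problems and generalized Hamilton-Jacobi-Bellman equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the discretization of stochastic exit time control problems whose cost is given by a nonlinear backward stochastic differential equation. The coefficients are Lipschitz continuous and the diffusion may degenerate. We first show that controls which are constant on time intervals of length $h$ reach the value function up to $Ch^{1/2}$. We then turn to the equation
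\[
\left\{
\begin{array}{l}
\inf\limits_{v\in V}\left\{\mathcal{L}(x,v)u(x)+f(x,u(x),\nabla u(x)\sigma(x,v),v)\right\}=0,\quad x\in D,\medskip\\
u(x)=g(x),\quad x\in\partial D,
\end{array}
\right.
\]
and prove that every monotone scheme of Markov chain type with steps of size at most $\ell$, under the usual consistency conditions, has error at most $C\ell^{1/2}$. Both exponents are optimal. They improve the general exponents $1/4$ and $1/5$ known for classical costs. The generator $f$ need not be convex or concave, and the weights of the scheme need no regularity.
\end{abstract}

\section{Introduction}
Crandall and Lions \cite{CL} proved that monotone schemes for first order Hamilton-Jacobi equations converge with order $1/2$. For second order equations, Barles and Souganidis \cite{BS} established convergence without a rate. In stochastic control these schemes appear as Markov chain approximations; see Kushner and Dupuis \cite{KD}.

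Error bounds for degenerate Hamilton-Jacobi-Bellman (HJB) equations go back to Krylov \cite{K97,K00}. His method of shaking the coefficients produces smooth subsolutions, and for standard finite differences it gives the order $1/2$ for one side of the error. The other side is harder. Krylov obtained the order $1/27$, and Barles and Jakobsen \cite{BJ05,BJ07} raised it to $1/5$ by means of switching systems. The two-sided order $1/2$ is known for schemes with additional structure, in particular when the square roots of the weights are Lipschitz continuous; see \cite{BJ02,K05}, and \cite{DK} for equations in domains. A closely related question is how much a controller loses by acting only at the times $0,h,2h,\dots$. Krylov \cite{K99} bounded this loss by $Ch^{1/6}$, and Jakobsen, Picarelli and Reisinger \cite{JPR} by $Ch^{1/4}$. To our knowledge, $1/5$ and $1/4$ are the best general exponents so far. All these works rely on the convexity or concavity of the equation. Without it, algebraic rates are known in the uniformly elliptic case \cite{CS,K15}.

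We address both questions for the exit time problem of Buckdahn and Nie \cite{BN}, which builds on Peng \cite{P92} and on Lions and Menaldi \cite{LM}. The state follows the stochastic differential equation
\begin{equation}\label{SDE}
dX_t=b(X_t,v_t)dt+\sigma(X_t,v_t)dB_t,\qquad X_0=x,
\end{equation}
until its exit time $\tau$ from an open set $D\subset\R^d$. The cost is $J(x,v):=Y_0$, where $(Y,Z)$ solves the backward stochastic differential equation (BSDE)
\begin{equation}\label{BSDE}
-dY_t=f(X_t,Y_t,Z_t,v_t)dt-Z_tdB_t,\quad t<\tau,\qquad Y_\tau=g(X_\tau)\ \text{ on }\{\tau<\infty\}.
\end{equation}
For non-degenerate $\sigma$, it is shown in \cite{BN} that the value function $u:=\inf_vJ(\cdot,v)$ is $1/2$-H\"older continuous, satisfies the dynamic programming principle, and is the viscosity solution of
\begin{equation}\label{HJB}
\inf_{v\in V}\left\{\mathcal{L}(x,v)u+f(x,u,\nabla u\,\sigma(x,v),v)\right\}=0\ \text{ in }D,\qquad u=g\ \text{ on }\partial D.
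\end{equation}
Here $\mathcal{L}(x,v)\phi:=\frac12\mathrm{Tr}(\sigma\sigma^*(x,v)D^2\phi)+\nabla\phi\,b(x,v)$.

Our aim is to make dynamic programming quantitative, with the best exponent. We allow $\sigma$ to degenerate, and $D=\R^d$ is included. Let $u_h$ be the value over controls that are constant on each interval $[nh,(n+1)h)$, and let $u^\ell$ solve a scheme of Markov chain type with steps of size at most $\ell$. Theorems \ref{step theorem} and \ref{scheme theorem} state that
\[
0\le u_h-u\le Ch^{1/2},\qquad\qquad |u^\ell-u|\le C\ell^{1/2}.
\]
Neither exponent can be improved. Theorem \ref{horizon theorem} gives the first estimate also for the finite horizon problem of \cite{K99,JPR}. The second estimate covers Kushner's scheme and the generalized finite differences of \cite{BZ} with a bounded stencil. It does not cover abstract monotone schemes without a Markov chain form, which \cite{BJ05,BJ07} also allow. Equation (\ref{HJB}) is in general neither convex nor concave, and we know of no earlier rate for it in the degenerate case with a general generator $f$.

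The first step is to turn a discrete subsolution into a smooth one. We use a sup-convolution, in the role of Krylov's shaking, followed by a mollification. A Taylor expansion would force us to mollify at a scale much larger than $\sqrt h$, and this is where the earlier arguments lose. Instead, we find a single kernel $\rho$ such that, for every small Gaussian step $P=e^{\mathcal A}$,
\[
\mathcal A\rho=(P-I)\widetilde\rho\qquad\text{for some }\ 0\le\widetilde\rho\le2\rho .
\]
Discrete inequalities then become differential inequalities, with no consistency error, at the scale $\sqrt h$ itself. To deal with a non-concave $f$ we add the cost as a state variable, as in stochastic target problems \cite{ST}, and mollify in $\R^{d+1}$.

In a second step we check that both discretizations give discrete subsolutions. For a scheme we freeze the control during a time $\ell$, and compare the resulting Markov chain with one Gaussian step in the quadratic Wasserstein distance. This uses a Gaussian interpolation in the spirit of Zhai \cite{Z} and Bonis \cite{Bo}, adapted to martingales with degenerate and varying covariance.

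Section 2 contains the assumptions and the facts on BSDEs that we need. The regularization is carried out in Section 3. Section 4 treats piecewise constant controls, and Section 5 monotone schemes.

\section{Formulation of the problem}
Let $B$ be an $m$-dimensional Brownian motion with its augmented filtration, and let $V$ be a compact metric space. We write $\mathcal V$ for the progressively measurable $V$-valued processes, and $\mathcal V_h$ for those which are constant on each $[nh,(n+1)h)$. Vectors, matrices and tensors carry the Euclidean norm; gradients and the variable $z$ are rows. The space $C_b^k$ consists of the $C^k$ functions on $\R^d$ which are bounded together with their derivatives up to order $k$.

The functions $b,\sigma,f$ are continuous and defined for all $x\in\R^d$. We assume, with positive constants $L,M,\alpha,\gamma$ and with $\beta\ge0$:
\begin{itemize}
\item[$(H_1)$] $|b|\le M$, $|\sigma|\le L$, and $|b(x,v)-b(x',v)|+|\sigma(x,v)-\sigma(x',v)|\le L|x-x'|$.
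\item[$(H_2)$] $|f(x,0,0,v)|\le M$, and
\[
\begin{array}{rl}
(i)&|f(x,y,z,v)-f(x',y,z',v)|\le L|x-x'|+\beta|z-z'|,\medskip\\
(ii)&\alpha(y'-y)\le f(x,y,z,v)-f(x,y',z,v)\le L(y'-y)\quad\text{for }y\le y'.
\end{array}
\]
\item[$(H_3)$] $\alpha\ge\delta^++\beta^2/2+\gamma$, where
\[
\delta:=\sup_{x\ne x',\,v}\frac{\frac12|\sigma(x,v)-\sigma(x',v)|^2+(x-x')\cdot(b(x,v)-b(x',v))}{|x-x'|^2}.
\]
\item[$(H_4)$] $g\in C_b^3$, and $D=\{\psi>0\}$ for some $\psi\in C_b^3$ with
\[
\mathcal L(x,v)\psi+\beta|\nabla\psi\,\sigma(x,v)|-\alpha\psi\le-1\quad\text{on }\overline D\times V.
\]
\end{itemize}

\begin{remark}
$(H_3)$ is the condition on the discount used in \cite{BN}. Barriers as in $(H_4)$ go back to \cite{LM}. For $D=\R^d$ one takes $\psi=1/\alpha$. For a bounded $C^3$ domain, $(H_4)$ holds as soon as $\sigma$ does not degenerate in the normal direction on $\partial D\times V$: take for $\psi$ a sufficiently concave nondecreasing function of the signed distance, constant away from $\partial D$.
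\end{remark}

Let $\tau:=\inf\{t\ge0:X_t\notin D\}$. Under $(H_2)$, with $g$ bounded, BSDE (\ref{BSDE}) has a unique solution with $Y$ bounded \cite{BH,R}. For $x\in D$ we put
\[
u(x):=\inf_{v\in\mathcal V}J(x,v),\qquad u_h(x):=\inf_{v\in\mathcal V_h}J(x,v),
\]
and for smooth $\phi$ we write
\[
H\phi(x,v):=\mathcal L(x,v)\phi(x)+f(x,\phi(x),\nabla\phi(x)\sigma(x,v),v).
\]
In Section 4 we shall only need the following weaker form of $(H_4)$.
\begin{itemize}
\item[$(H_4')$] There are $\phi_-,\phi_+\in C_b^2$, $L$-Lipschitz, bounded by $M$ and equal to $g$ on $\partial D$, such that $H\phi_-\ge0$ on $\R^d\times V$ and $H\phi_+\le0$ on $D\times V$.
\end{itemize}

\begin{lemma}\label{barrier lemma}
Suppose $(H_1)$, $(H_2)$ and $(H_4)$. After changing $f$ outside $\overline D$ and enlarging $L$ and $M$, condition $(H_4')$ holds with $\phi_\pm=g\pm k\psi$ for some $k>0$. Moreover, $H\phi_-\ge1$ on $\R^d\times V$ and $H\phi_+\le-1$ on $D\times V$.
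\end{lemma}
\begin{proof}
On $\overline D\times V$ we have $H\phi_+\le Hg-k$ and $H\phi_-\ge Hg+k$, so we take $k=1+\sup|Hg|$. The function $H\phi_-$ is bounded and Lipschitz in $x$, uniformly in $v$. Hence it suffices to add to $f$ a large multiple of $\min\{\mathrm{dist}(x,D),1\}$.
\end{proof}

This change affects neither the costs nor the schemes of Section 5. Whenever $(H_4)$ is assumed, we suppose that it has been made.

We end this section with some standard facts on BSDEs; see \cite{EPQ}. By $(H_2)$,
\begin{equation}\label{linear}
f(x,y,z,v)-f(x,y',z',v)=-c\,(y-y')+(z-z')\theta,\qquad c\in[\alpha,L],\quad|\theta|\le\beta,
\end{equation}
where $c$ and $\theta\in\R^m$ are measurable functions of the arguments. For a bounded stopping time $\Theta$ and a bounded $\mathcal F_\Theta$-measurable $\eta$, let $G_\Theta[\eta]=G^{x,v}_\Theta[\eta]$ be Peng's backward semigroup. This is the initial value of the BSDE on $[0,\Theta]$ with generator $f(X_t,\cdot,\cdot,v_t)$ and terminal value $\eta$. Formula (\ref{linear}), It\^o's formula and Girsanov's theorem give the next lemma.

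\begin{lemma}\label{BSDE lemma}
Let $\phi\in C_b^2$ and $(r,z)\in\R\times\R^{1\times m}$. Each of the identities
\begin{align}
G_\Theta[\eta]-G_\Theta[\eta']&=E^{\mathbb Q}\big[\Gamma_\Theta(\eta-\eta')\big],\label{id1}\\
G_\Theta[\phi(X_\Theta)]-\phi(x)&=E^{\mathbb Q}\int_0^\Theta\Gamma_t\,H\phi(X_t,v_t)dt,\label{id2}\\
G_\Theta[\eta]-r&=E^{\mathbb Q}\Big[\Gamma_\Theta(\eta-r)+\int_0^\Theta\Gamma_t\big(f(X_t,r,z,v_t)-z\theta_t\big)dt\Big]\label{id3}
\end{align}
holds with its own processes $c_t\in[\alpha,L]$ and $|\theta_t|\le\beta$. Here $\Gamma_t=\exp(-\int_0^tc_sds)$, and $\widetilde B_t=B_t-\int_0^t\theta_sds$ is a Brownian motion under $\mathbb Q$. The conditional versions hold as well.
\end{lemma}

Taking $\Theta=n\wedge\tau$ in (\ref{id1}) and (\ref{id2}) and letting $n\to\infty$, we find for $w\in C_b^2$ and $\varepsilon\ge0$:
\begin{equation}\label{verification}
Hw\ge-\varepsilon\text{ on }D\times V,\quad w\le g+\varepsilon\text{ on }\partial D\quad\Longrightarrow\quad w\le u+(1+\alpha^{-1})\varepsilon\text{ in }D.
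\end{equation}
In the same way, $(H_4')$ gives $\phi_-\le J(\cdot,v)\le\phi_+$ in $D$ for every $v\in\mathcal V$.

\section{Regularization of discrete subsolutions}
In this section we assume $(H_1)$-$(H_3)$ and
\begin{equation}\label{size}
0<h\le1,\qquad M\sqrt h\le L.
\end{equation}
The constants $C$ and $h_0$ depend only on $d,m,L,\alpha,\beta,\gamma$ and on the constant $C_0$ below. They do not depend on $M$, which will matter in Theorem \ref{horizon theorem}. Let $\Pi\subset\R^d$ be a Borel set meeting every ball of radius one, and let $V_0$ be dense in $V$. The letter $\xi$ always denotes a random vector with law $N(0,hI_m)$. By the Cauchy-Schwarz inequality, for every Borel function $F\ge0$ and $|\theta|\le\beta$,
\begin{equation}\label{shift}
EF(\xi+h\theta)=E\big[e^{\theta\cdot\xi-h|\theta|^2/2}F(\xi)\big]\le e^{\beta^2h/2}\big(EF(\xi)^2\big)^{1/2}.
\end{equation}

\begin{definition}\label{def sub}
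A bounded Borel function $\uu:\Pi\to\R$ is an $h$-subsolution with constant $C_0$ if the following holds for all $(y,r,z,v)\in\Pi\times\R\times\R^{1\times m}\times V_0$. There are $\theta\in\R^m$ with $|\theta|\le\beta$ and, on some probability space, random variables $\eta\in\Pi$, $\Gamma\in[e^{-Lh},e^{-\alpha h}]$ and $\xi$, such that
\begin{equation}\label{sub a}
\uu(y)-r\le E\big[\Gamma(\uu(\eta)-r)\big]+h\big(f(y,r,z,v)-z\theta\big)+C_0h^{3/2}+C_0h^2(|r|+|z|),
\end{equation}
and such that $R:=\eta-y-hb(y,v)-\sigma(y,v)(\xi+h\theta)$ satisfies
\begin{equation}\label{sub b}
|ER|\le C_0h^{3/2},\qquad\|R\|_{L^2}\le C_0h.
\end{equation}
\end{definition}

We shall check this property by means of the following criterion.

\begin{lemma}\label{criterion}
Suppose that for each $(y,r,z,v)$ there are processes $X_t\in\Pi$, $c_t\in[\alpha,L]$, $|\theta_t|\le\beta$ and a vector $\xi$ with the following properties: $E|X_t-y|^2\le C_1h$ for $t\le h$; with $\Gamma_t=\exp(-\int_0^tc_sds)$,
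\begin{equation}\label{dynkin}
\uu(y)-r\le E\Big[\Gamma_h(\uu(X_h)-r)+\int_0^h\Gamma_t\big(f(X_t,r,z,v)-z\theta_t\big)dt\Big];
\end{equation}
and the vector
\[
R':=X_h-y-\int_0^h\big(b(X_t,v)+\sigma(X_t,v)\theta_t\big)dt-\sigma(y,v)\xi
\]
satisfies (\ref{sub b}) with constant $C_1$. Then $\uu$ is an $h$-subsolution, with $C_0$ depending only on $C_1,L,\beta$.
\end{lemma}
\begin{proof}
Take $\eta=X_h$, $\Gamma=\Gamma_h$ and $\theta=h^{-1}E\int_0^h\theta_tdt$. Since $0\le1-\Gamma_t\le Lh$ and $|f(y,r,z,v)|\le M+L|r|+\beta|z|$, inequality (\ref{sub a}) follows from (\ref{dynkin}) and (\ref{size}). The difference $R-R'$ is the sum of $\sigma(y,v)\int_0^h(\theta_t-\theta)dt$, which is centered and bounded by $2L\beta h$, and of a term whose $L^2$ norm is $O(h^{3/2})$.
\end{proof}

Let $\uu$ be an $h$-subsolution with $|\uu|\le M$. We put $K:=L\max\{1,2/\gamma\}$ and
\[
\varphi(\zeta):=(h+|\zeta|^2)^{1/2},\qquad U(x):=\sup_{y\in\Pi}\{\uu(y)-K\varphi(x-y)\},\quad x\in\R^d.
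\]
The function $U$ is $K$-Lipschitz, and $|U|\le M+2K$. It satisfies a one-step inequality in which the coefficients may be frozen at any point.

\begin{lemma}\label{sup lemma}
Let $h\le h_0$, $x,x_0\in\R^d$, $v\in V_0$ and $|z|\le KL$. Put $b_0=b(x_0,v)$, $\sigma_0=\sigma(x_0,v)$ and $\mathcal E=\sqrt h+|x-x_0|^2/\sqrt h$. Then, for some $\theta$ with $|\theta|\le\beta$,
\[
U(x)\le EU\big(x+hb_0+\sigma_0(\xi+h\theta)\big)+h\big(f(x_0,U(x),z,v)-z\theta\big)+Ch\mathcal E.
\]
\end{lemma}
\begin{proof}
Choose $y\in\Pi$ with $\uu(y)-K\varphi(x-y)\ge U(x)-h^2$, and put $\zeta=x-y$ and $\omega=\varphi(\zeta)\ge\sqrt h$. Note that $|x-x_0|\le\mathcal E$. We apply Definition \ref{def sub} with $r=U(x)$, and set $X'=x+hb_0+\sigma_0(\xi+h\theta)$. We have
\[
\uu(\eta)-r\le U(X')-U(x)+K\varphi(X'-\eta),\qquad E|U(X')-U(x)|\le C\sqrt h.
\]
Since $|1-\Gamma|\le Lh$ and $|y-x_0|\le\omega+\mathcal E$, inequality (\ref{sub a}) gives
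\begin{equation}\label{sup 1}
\begin{split}
K\omega\le{}&EU(X')-U(x)+h\big(f(x_0,U(x),z,v)-z\theta\big)\\
&+Ke^{-\alpha h}E\varphi(X'-\eta)+Lh\omega+Ch\mathcal E.
\end{split}
\end{equation}
Write $X'-\eta=\zeta+s-R$, where
\[
s=h\big(b_0-b(y,v)\big)+\big(\sigma_0-\sigma(y,v)\big)(\xi+h\theta),\qquad\|s\|_{L^2}\le C\sqrt h\,(\omega+|x-x_0|).
\]
We have $|\nabla\varphi|\le1$ and $D^2\varphi\le h^{-1/2}I$. Also $|\nabla\varphi(\zeta+s)-\nabla\varphi(\zeta)|\le2|s|/\omega$, because $\nabla\varphi(\zeta)$ is a projection of the unit vector in the direction $(\sqrt h,\zeta)$. Hence, by (\ref{sub b}),
\[
E\varphi(\zeta+s-R)-E\varphi(\zeta+s)\le|ER|+\frac2\omega\|s\|_{L^2}\|R\|_{L^2}+\frac{\|R\|_{L^2}^2}{\sqrt h}\le Ch\mathcal E.
\]
Next, by (\ref{shift}), $(H_1)$ and the definition of $\delta$,
\begin{align*}
e^{-\beta^2h/2}E\varphi(\zeta+s)&\le\big(h+|\zeta+h(b_0-b(y,v))|^2+h|\sigma_0-\sigma(y,v)|^2\big)^{1/2}\\
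&\le\big(\omega^2(1+2\delta^+h+Ch^2)+Ch(\omega|x-x_0|+|x-x_0|^2)\big)^{1/2}\\
&\le\omega(1+\delta^+h+Ch^2)+Ch\mathcal E.
\end{align*}
By $(H_3)$ we obtain $e^{-\alpha h}E\varphi(X'-\eta)\le\omega(1-\gamma h/2)+Ch\mathcal E$ for small $h$. As $K\gamma/2\ge L$, the terms containing $\omega$ can be dropped from (\ref{sup 1}).
\end{proof}

We now construct the kernel mentioned in the introduction.

\begin{lemma}\label{kernel lemma}
For each $n\ge1$ there are $\varepsilon_0>0$ and a smooth function $\rho>0$ on $\R^n$, with $|D^j\rho(x)|\le C_j(1+|x|)^{-n-5}$ for all $j\ge0$, which have the following property. Let $\mathcal N$ be a Gaussian vector with mean $\mu$ and covariance $\Sigma$, possibly singular, such that $|\mu|+|\Sigma|\le\varepsilon_0$. Put
\[
P\phi:=E\phi(\cdot+\mathcal N),\qquad\mathcal A\phi:=\nabla\phi\,\mu+\tfrac12\mathrm{Tr}(\Sigma D^2\phi).
\]
If $W$ and $Q\ge0$ are continuous, grow at most like $|x|^4$, and satisfy $PW-W\ge-Q$, then $\mathcal A(\rho*W)\ge-2\rho*Q$.
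\end{lemma}
\begin{proof}
Let $\kappa\ge0$ be a nonzero Schwartz function whose Fourier transform $\widehat\kappa$ has compact support. One may take $\kappa=|\kappa_1|^2$ with $\widehat{\kappa}_1\in C_c^\infty$. Put $\rho_0(x)=(1+|x|)^{-n-5}$ and $\rho=\kappa*\rho_0$. From
\begin{equation}\label{peetre}
(1+|y|)^{-n-5}\rho_0(x)\le\rho_0(x-y)\le(1+|y|)^{n+5}\rho_0(x)
\end{equation}
we get the bounds on $D^j\rho$, and $\rho\ge c_0\rho_0$ for some $c_0>0$.

The operators $\mathcal A$ and $P$ are the Fourier multipliers with symbols $s(p)=i\mu\cdot p-\frac12\Sigma p\cdot p$ and $e^{s(p)}$. If $\varepsilon_0$ is small, then $|s|\le1$ on the support of $\widehat\kappa$. The function $s/(e^s-1)$ is holomorphic for $|s|<2\pi$ and equals $1$ at $0$. So we can define a real Schwartz function $\widetilde\kappa$ by
\[
\widehat{\widetilde\kappa}=\frac{s}{e^s-1}\,\widehat\kappa .
\]
Then $P\widetilde\kappa-\widetilde\kappa=\mathcal A\kappa$, and $\widetilde\kappa\to\kappa$ in the Schwartz space as $(\mu,\Sigma)\to0$. For small $\varepsilon_0$, (\ref{peetre}) shows that $\widetilde\rho:=\widetilde\kappa*\rho_0$ satisfies $|\widetilde\rho-\rho|\le c_0\rho_0\le\rho$. Thus $0\le\widetilde\rho\le2\rho$, and
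\[
\mathcal A(\rho*W)=(P\widetilde\rho-\widetilde\rho)*W=\widetilde\rho*(PW-W)\ge-2\rho*Q.
\]
\end{proof}

\begin{theorem}\label{regularization}
Suppose $(H_1)$-$(H_3)$, (\ref{size}) and $h\le h_0$. Let $\uu$ be an $h$-subsolution with $|\uu|\le M$ and $\uu\le\overline\phi$ on $\Pi$, where $\overline\phi$ is $L$-Lipschitz on $\R^d$. Then there is a bounded, smooth, $K$-Lipschitz function $w$ such that
\begin{gather}
Hw\ge-C\sqrt h\ \text{ on }\R^d\times V,\qquad|D^jw|\le Ch^{(1-j)/2},\quad1\le j\le4,\label{w1}\\
w\ge\uu-C\sqrt h\ \text{ on }\Pi,\qquad w\le\overline\phi+C\sqrt h\ \text{ on }\R^d.\label{w2}
\end{gather}
\end{theorem}
\begin{proof}
\textbf{Step 1: Construction.} Let $\varepsilon=A\sqrt h$, where the constant $A\ge1$ is fixed in Step 2. Take $\rho$ from Lemma \ref{kernel lemma} with $n=d+1$, and $\rho_\varepsilon=\varepsilon^{-d-1}\rho(\cdot/\varepsilon)$. On $\R^d\times\R$ we define
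\[
W(x,r):=\big((U(x)-r)^+\big)^2,\qquad\Xi:=\rho_\varepsilon*W.
\]
Since $\rho>0$, we have $\partial_r\Xi<0$, and $\Xi(x,\cdot)$ decreases from $\infty$ to $0$. Hence the equation
\begin{equation}\label{implicit}
\Xi(x,w(x))=\varepsilon^2
\end{equation}
defines a smooth function $w$. It is $K$-Lipschitz, because $\Xi(x+e,r+K|e|)\le\Xi(x,r)$.

For fixed $x$, the rescaled function $\varepsilon^{-2}\Xi(x+\varepsilon x',U(x)+\varepsilon r')$ is the convolution of $\rho$ with $((U'(x')-r')^+)^2$, where $|U'(x')|\le K|x'|$. At $x'=0$ it tends to $0$ as $r'\to\infty$ and to $\infty$ as $r'\to-\infty$. On bounded sets its derivatives are bounded, and its derivative in $r'$ is bounded away from zero. All this is uniform over such $U'$. Consequently,
\begin{equation}\label{w3}
|w-U|\le C_2\varepsilon,\qquad-\partial_r\Xi(x,w(x))\ge\varepsilon/C_2,\qquad|D^jw|\le C_2\varepsilon^{1-j},\quad1\le j\le4,
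\end{equation}
where $C_2$ depends only on $d$ and $K$. As $U\ge\uu-K\sqrt h$ on $\Pi$ and $U\le\overline\phi$ on $\R^d$, it only remains to prove the bound on $Hw$.

\textbf{Step 2: A linear inequality for $W$.} Fix $x_0\in\R^d$ and $v\in V_0$, let $b_0,\sigma_0,\mathcal E$ be as in Lemma \ref{sup lemma}, and put
\[
r_0=w(x_0),\qquad z=\nabla w(x_0)\sigma_0,\qquad F=f(x_0,r_0,z,v).
\]
Let $P$ and $\mathcal A$ be the operators associated with the Gaussian vector
\[
\mathcal N=(hb_0+\sigma_0\xi,\,-hF+z\xi)\in\R^{d+1}.
\]
We have $|z|\le KL$ and $|r_0|\le M+2K+C_2\varepsilon$. By (\ref{size}), the mean and the covariance of $\mathcal N/\varepsilon$ are bounded by $C/A+Ch$, with $C$ independent of $A$. We fix $A$ large and $h_0$ small, so that Lemma \ref{kernel lemma} applies to $\mathcal N/\varepsilon$.

Since $|U(x)-r_0|\le C\mathcal E$, Lemma \ref{sup lemma} gives, for every $(x,r)$ and some $\theta$ depending on $x$,
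\[
U(x)-r\le E\Big[U\big(x+hb_0+\sigma_0(\xi+h\theta)\big)-\big(r-hF+z(\xi+h\theta)\big)\Big]+Ch\mathcal E.
\]
We take positive parts and use (\ref{shift}), which removes $\theta$:
\[
W^{1/2}\le e^{\beta^2h/2}(PW)^{1/2}+Ch\mathcal E.
\]
Squaring, with $(p+hq)^2\le(1+h)p^2+2hq^2$, we obtain
\[
PW-W\ge-Ch\,(W+\mathcal E^2)\quad\text{on }\R^{d+1}.
\]

\textbf{Step 3: Conclusion.} At $(x_0,r_0)$ we have $\rho_\varepsilon*W=\varepsilon^2$, and $\rho_\varepsilon*\mathcal E^2\le C\varepsilon^2$ because $\rho$ has a finite fourth moment. By Lemma \ref{kernel lemma}, rescaled by $\varepsilon$,
\[
\mathcal A\Xi(x_0,r_0)\ge-Ch\varepsilon^2.
\]
On the other hand, applying $\mathcal L(x_0,v)$ to (\ref{implicit}) and recalling that $z=\nabla w(x_0)\sigma_0$, we find
\[
\mathcal A\Xi(x_0,r_0)=-h\,\partial_r\Xi(x_0,r_0)\big(\mathcal L(x_0,v)w(x_0)+F\big).
\]
By (\ref{w3}), $Hw(x_0,v)\ge-C\varepsilon$. This extends to all $v\in V$ by continuity.
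\end{proof}

\section{Piecewise constant controls}
Our first main result is the following.

\begin{theorem}\label{step theorem}
Suppose $(H_1)$-$(H_4)$. There is a constant $C$ such that, for all $0<h\le1$,
\[
0\le u_h(x)-u(x)\le C\sqrt h,\qquad x\in D.
\]
If (\ref{size}) holds and $h\le h_0$, then $(H_4)$ may be replaced by $(H_4')$, and $C$ and $h_0$ depend only on $d,m,L,\alpha,\beta,\gamma$.
\end{theorem}

The proof needs two lemmas, in which we assume $(H_1)$-$(H_3)$, $(H_4')$ and (\ref{size}). Let $V_0$ be a countable dense subset of $V$, whose points we regard as constant controls. Let $\mathcal B$ be the set of Borel functions $\phi$ on $\R^d$ with $\phi_-\le\phi\le\phi_+$ in $D$ and $\phi=\phi_-$ outside $D$. For $\phi\in\mathcal B$ we put
\[
\mathcal T\phi(x):=\inf_{v\in V_0}G^{x,v}_{h\wedge\tau}[\phi(X_{h\wedge\tau})],\quad x\in D,\qquad\mathcal T\phi:=\phi_-\text{ outside }D.
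\]
The state and its exit time are jointly measurable in $(x,\omega)$. By Picard iteration so is the solution of the BSDE, and $\mathcal T\phi$ is therefore Borel.

\begin{lemma}\label{fixed point}
The operator $\mathcal T$ has a fixed point $\uu\in\mathcal B$, and $u_h\le\uu+Ch$ in $D$.
\end{lemma}
\begin{proof}
By (\ref{id1}) and (\ref{id2}), $\mathcal T$ maps $\mathcal B$ into itself. All elements of $\mathcal B$ agree on $\partial D$, so (\ref{id1}) shows that $\mathcal T$ contracts the supremum norm by the factor $e^{-\alpha h}$. Let $\uu$ be its fixed point.

Choose a Borel map $\pi:\R^d\to V_0$ which, on $D$, attains the infimum in $\mathcal T\uu$ up to $h^2$. Define $v\in\mathcal V_h$ recursively by $v_t=\pi(X_{nh})$ on $[nh,(n+1)h)$, and let $y_n=G^{x,v}_{nh\wedge\tau}[\uu(X_{nh\wedge\tau})]$. The increments of $B$ after time $nh$ are independent of the past. Hence the BSDE defining $y_{n+1}$ has, at time $nh\wedge\tau$, a value at most $\uu(X_{nh\wedge\tau})+h^21_{\{\tau>nh\}}$. By (\ref{id1}), $y_{n+1}\le y_n+h^2e^{-\alpha nh}$ and $y_n\to J(x,v)$. Since $y_0=\uu(x)$, the lemma follows.
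\end{proof}

\begin{lemma}\label{step sub}
The function $\uu$ is an $h$-subsolution on $\Pi=\R^d$, with $C_0$ depending only on $L$ and $\beta$.
\end{lemma}
\begin{proof}
Fix $y\in\R^d$ and $v\in V_0$. Let $Y$ solve the BSDE on the whole interval $[0,h]$ with terminal value $\uu(X_h)$, where $X_0=y$. Since $\uu\ge\phi_-$ and $H\phi_-\ge0$ everywhere, we have $Y_t\ge\phi_-(X_t)$. If $y\notin D$, this gives $Y_0\ge\uu(y)$. If $y\in D$, it gives $Y_{h\wedge\tau}\ge\uu(X_{h\wedge\tau})$, and then $Y_0\ge\mathcal T\uu(y)=\uu(y)$.

By (\ref{id3}), inequality (\ref{dynkin}) holds under $\mathbb Q$. Under this measure $X$ has drift $b+\sigma\theta_t$, so $E^{\mathbb Q}|X_t-y|^2\le Ch$ by (\ref{size}). With $\xi=\widetilde B_h$, the vector
\[
R'=\int_0^h\big(\sigma(X_t,v)-\sigma(y,v)\big)d\widetilde B_t
\]
is centered and has $L^2$ norm at most $Ch$. Lemma \ref{criterion} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{step theorem}]
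The costs are bounded, so by Lemma \ref{barrier lemma} it is enough to prove the second assertion. We apply Theorem \ref{regularization} to $\uu$, with $\overline\phi=\max\{\phi_-,\phi_+\}$. Then $w\le g+C\sqrt h$ on $\partial D$. Lemma \ref{fixed point}, (\ref{w2}) and (\ref{verification}) give
\begin{equation}\label{sandwich}
u\le u_h\le w+C\sqrt h\le u+C'\sqrt h\quad\text{in }D.
\end{equation}
\end{proof}

Letting $h\to0$ in (\ref{sandwich}), we also see that $u$ is $K$-Lipschitz.

We next consider the problem of \cite{K99,JPR}, in which the terminal cost is only Lipschitz.

\begin{theorem}\label{horizon theorem}
Let $b,\sigma,f_0$ be bounded continuous functions of $(t,x,v)\in[0,T]\times\R^d\times V$, Lipschitz in $x$ and $1/2$-H\"older in $t$, uniformly in the other variables. Let $g$ be bounded and Lipschitz, and put
\[
J_T(x,v)=E\Big[g(X_T)+\int_0^Tf_0(t,X_t,v_t)dt\Big].
\]
Then there is a constant $C$ such that, for all $x\in\R^d$ and $0<h\le1$,
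\[
0\le\inf_{v\in\mathcal V_h}J_T(x,v)-\inf_{v\in\mathcal V}J_T(x,v)\le C\sqrt h.
\]
\end{theorem}
\begin{proof}
Extend the coefficients constantly in $t$ outside $[0,T]$. Mollify them in $t$ at the scale $h$, and mollify $g$ at the scale $\sqrt h$. By the standard $L^2$ estimate for (\ref{SDE}), each cost changes by at most $C\sqrt h$. The time derivatives of the coefficients and $D^2g$ are now bounded by $Ch^{-1/2}$.

Add the state variable $x^0=t/\sqrt h$, whose drift is $h^{-1/2}$, and let $D=\{t<T\}$. The coefficients are Lipschitz in $(x^0,x)$ uniformly in $h$. Thus we can fix $\alpha\ge\delta^++1$ independently of $h$. With $\psi=\tanh(T-t)$ and a constant $k>0$, put
\[
f=e^{-\alpha(T-t)^+}f_0-\alpha y+k(1+\alpha)h^{-1/2}\psi^-,\qquad\phi_\pm=g\pm kh^{-1/2}\psi.
\]
These functions are also Lipschitz uniformly in $h$, and the cost from $(0,x)$ equals $e^{-\alpha T}J_T(x,v)$. We have $\mathcal L\psi=\psi^2-1$, and $1-\psi^2+\alpha\psi+(1+\alpha)\psi^-\ge1$ everywhere. So $(H_4')$ holds for a large $k$ independent of $h$, with $M=Ch^{-1/2}$. After enlarging $L$ we have (\ref{size}), and Theorem \ref{step theorem} applies for $h\le h_0$. For $h>h_0$ the estimate is trivial.
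\end{proof}

\begin{remark}
The exponent in Theorem \ref{step theorem} is optimal. Let $D=\R$, $V=\{0,1\}$, $b=0$ and $\sigma=v$. Let $\Upsilon$ be even, smooth on $[0,\infty)$, constant near infinity, equal to $|x|$ on $[-1,1]$ and at least $1$ elsewhere. Put
\[
f=-y+(2-v)\Upsilon(x)-\tfrac v2\Upsilon''(x),\qquad\Upsilon''(0):=0.
\]
If $\Lambda$ is the local time of $X$ at $0$, the It\^o-Tanaka formula gives
\[
J(x,v)=\Upsilon(x)+E\int_0^\infty e^{-t}\big((1-v_t)\Upsilon(X_t)dt+d\Lambda_t\big).
\]
Stopping the motion at $0$ shows that $u=\Upsilon$. Now let $x=\sqrt h$ and $v\in\mathcal V_h$, and let $\Theta$ be the first time at which $v=1$. With $c_1=E|1+B_1|-1\in(0,1)$,
\[
J(x,v)-u(x)\ge\sqrt h\,E\big[1-e^{-\Theta}+c_1e^{-\Theta-h}\big]\ge c_1e^{-1}\sqrt h.
\]
\end{remark}

\section{Monotone schemes for the generalized HJB equation}
From now on we assume $(H_1)$-$(H_4)$, and the constants may depend on all the data in these assumptions. Let $0<\ell\le1$, and let $\Pi\subset\R^d$ be a countable set meeting every ball of radius one. For $x\in\Pi$, $v\in V$ and $e\in\Pi-x$, we are given weights $q_e(x,v)\ge0$ and $\lambda_e(x,v)\in\R^{1\times m}$. With $\Delta_e\phi(x):=\phi(x+e)-\phi(x)$, put
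\[
S\phi(x,v):=\sum_eq_e\Delta_e\phi(x)+f\Big(x,\phi(x),\sum_e\lambda_e\Delta_e\phi(x),v\Big).
\]
We consider the scheme
\begin{equation}\label{scheme}
\left\{
\begin{array}{ll}
\inf\limits_{v\in V}Su^\ell(x,v)=0,&x\in\Pi\cap D,\medskip\\
u^\ell(x)=g(x),&x\in\Pi\setminus D,
\end{array}
\right.
\end{equation}
under the following monotonicity and consistency condition.
\begin{itemize}
\item[$(H_5)$] The weights vanish for $|e|>\ell$, $\sup_{x,v}\sum_e(q_e+|\lambda_e|)<\infty$, and $\beta|\lambda_e|\le q_e$. For all $|\theta|\le\beta$, the nonnegative weights $q_e^\theta:=q_e+\lambda_e\theta$ satisfy, on $\Pi\times V$,
\[
\Big|\sum_eq^\theta_e\,e-b-\sigma\theta\Big|\le L\sqrt\ell,\quad\Big|\sum_eq_e^\theta\,ee^*-\sigma\sigma^*\Big|\le L\ell,\quad\Big|\sum_eq_e^\theta\,e^{\otimes3}\Big|\le L\ell^2.
\]
\end{itemize}
By (\ref{linear}) and Taylor's formula, $(H_5)$ gives the familiar estimate
\begin{equation}\label{consistency}
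|S\phi-H\phi|\le C\big(\sqrt\ell\,\|D\phi\|_\infty+\ell\|D^2\phi\|_\infty+\ell^2\|D^3\phi\|_\infty+\ell^2\|D^4\phi\|_\infty\big).
\end{equation}
The last two terms may be replaced by $\ell\|D^3\phi\|_\infty$.

\begin{remark}\label{examples}
Let $\Pi=\Delta x\,\mathbb Z^d$, and let $\sigma_i$ be the $i$-th row of $\sigma$. For the first order terms, give the steps $\pm\Delta x$ along the $i$-th axis the weights $q=(b_i^\pm+\beta|\sigma_i|/2)/\Delta x$ and $\lambda=\pm\sigma_i/(2\Delta x)$.

(i) Suppose that $\sigma\sigma^*=\sum_ka_k(x,v)e_ke_k^*$ with $a_k\ge0$ and finitely many fixed nonzero $e_k\in\mathbb Z^d$. Add the weight $a_k/(2\Delta x^2)$ to $q$ at the steps $\pm\Delta x\,e_k$. Then $(H_5)$ holds with $\ell=C\Delta x$, whatever the regularity of the $a_k$. This includes the schemes of \cite{KD,BZ}.

(ii) For arbitrary $\sigma$, let $k=\Delta x^{2/3}$. For each column $\sigma^j$, distribute the weight $1/(2k^2)$ from each of the points $\pm k\sigma^j$ to the neighbouring grid points by multilinear interpolation. This semi-Lagrangian scheme satisfies $(H_5)$ with $\ell=C\Delta x^{2/3}$.
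\end{remark}

Let $\partial_\ell D$ be the set of points of $\Pi\setminus D$ within distance $\ell$ of $\partial D$.

\begin{lemma}\label{discrete comparison}
The scheme (\ref{scheme}) has a unique bounded solution. Let $\phi$ be bounded and $\varepsilon\ge0$. If $\inf_vS\phi\ge-\alpha\varepsilon$ on $\Pi\cap D$ and $\phi\le g+\varepsilon$ on $\partial_\ell D$, then $\phi\le u^\ell+\varepsilon$ on $\Pi\cap D$. The symmetric statement for supersolutions also holds.
\end{lemma}
\begin{proof}
By (\ref{linear}), $S\phi-S\phi'=\sum_eq_e^\theta\Delta_e(\phi-\phi')-c(\phi-\phi')$. Choose $s>0$ with $s(2\sum_eq_e+L)<1$ on $\Pi\times V$, and put $\mathcal S\phi=\phi+s\inf_vS\phi$. Then, on $\Pi\cap D$,
\[
\mathcal S\phi-\mathcal S\phi'\le(1-s\alpha)\sup_{(\Pi\cap D)\cup\partial_\ell D}(\phi-\phi')^+ .
\]
The contraction principle gives $u^\ell$. Applying the inequality to $(\phi,u^\ell)$ and to $(u^\ell,\phi)$ gives the other assertions.
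\end{proof}

The next lemma compares the chain under a frozen control with a Gaussian step. We denote the quadratic Wasserstein distance by $\mathcal W_2$. We use the following fact (\cite{AGS}, Theorem 8.3.1). If $(\mu_t)$ is a weakly continuous family of positive probability densities with finite second moments, and $\partial_t\mu_t=\mathrm{div}\,\mathcal J_t$, then
\begin{equation}\label{BB}
\mathcal W_2(\mu_0,\mu_h)\le\int_0^h\Big(\int_{\R^d}\frac{|\mathcal J_t|^2}{\mu_t}dx\Big)^{1/2}dt.
\end{equation}

\begin{lemma}\label{CLT}
Let $h=\ell$, $y\in\Pi$ and $v\in V$, and let $\theta:\Pi\to\R^m$ satisfy $|\theta|\le\beta$. Let $X$ be the continuous time Markov chain which starts at $y$ and jumps from $x$ to $x+e$ at the rate $k_e(x):=q_e^{\theta(x)}(x,v)$. Put
\[
N_t:=X_t-y-\int_0^t\sum_ek_e(X_s)\,e\,ds.
\]
Then $E|X_t-y|^4\le Ch^2$ for $t\le h$. Moreover, on an extension of the probability space there is $\xi\sim N(0,hI_m)$ with
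\[
\|N_h-\sigma(y,v)\xi\|_{L^2}\le Ch.
\]
\end{lemma}
\begin{proof}
The process $N$ is a martingale with jumps at most $\ell$, and $\sum_ek_e|e|^2\le C$. Hence $E|N_t|^2\le Ct$ and $\frac d{dt}E|N_t|^4\le C(t+\ell^2)$. As the drift is bounded, the first assertion follows.

\textbf{Step 1: Interpolation.} Put $\sigma_0=\sigma(y,v)$, $a=\sigma_0\sigma_0^*$ and $\nu_t=\sigma(X_t,v)-\sigma_0$, so that $E|\nu_t|^4\le Ch^2$. We use orthonormal coordinates in which $a=\mathrm{diag}(a_1,\dots,a_d)$. Let $p=p_t$ be the centered Gaussian density with covariance $\Sigma=(h-t)a+\ell^2I$, and let
\[
\mu_t(x):=E\,p_t(x-N_t),\qquad0\le t\le h.
\]
In $\mathcal W_2$, $\mu_0$ is within $\sqrt d\,\ell$ of $N(0,ha)$, and $\mu_h$ is within $\sqrt d\,\ell$ of the law of $N_h$. By the gluing lemma for couplings, it is enough to show that $\mathcal W_2(\mu_0,\mu_h)\le Ch$.

Write $k_e=k_e(X_t)$, and let $\partial_e$ be the derivative along the vector $e$. By Dynkin's formula, $\partial_t\mu_t(x)$ is the expectation of
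\[
\sum_ek_e\big(p(\cdot-e)-p+\partial_ep\big)-\tfrac12\mathrm{Tr}(aD^2p),
\]
evaluated at $x-N_t$. By Taylor's formula this function equals $\mathrm{div}\,j$, where $j=j_2+j_3+j_4$ and
\[
j_2=\frac12\mathsf B\,(\nabla p)^*,\quad j_3=-\frac16\sum_ek_e\,e\,\partial_e^2p,\quad j_4=\frac16\sum_ek_e\,e\int_0^1(1-s)^3\partial_e^3p(\cdot-se)ds.
\]
Here $\mathsf B$ may be any matrix with symmetric part $\sum_ek_eee^*-a$. We take
\[
\mathsf B=2\nu_t\sigma_0^*+\nu_t\nu_t^*+\Big(\sum_ek_eee^*-\sigma\sigma^*(X_t,v)\Big).
\]
Let $\|j\|_*^2:=\int|j|^2p^{-1}dx$. The flux $\mathcal J_t=Ej(\cdot-N_t)$ satisfies $\int|\mathcal J_t|^2\mu_t^{-1}dx\le E\|j\|_*^2$, by the Cauchy-Schwarz inequality.

\textbf{Step 2: Estimate of the flux.} The operator norms of $\Sigma^{-1/2}$ and $\sigma_0^*\Sigma^{-1/2}$ are at most $\ell^{-1}$ and $(h-t)^{-1/2}$. Hence, by $(H_5)$,
\[
\|j_2\|_*=\tfrac12|\mathsf B\Sigma^{-1/2}|\le C\Big(\frac{|\nu_t|}{\sqrt{h-t}}+\frac{|\nu_t|^2}\ell+1\Big),\qquad\|j_3\|_*\le\frac C{\ell^2}\Big|\sum_ek_ee^{\otimes3}\Big|\le C.
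\]
Every step satisfies $|\Sigma^{-1/2}e|\le1$. Passing to the variable $\Sigma^{-1/2}x$, we get $\|\partial_e^3p(\cdot-se)\|_*\le C|\Sigma^{-1/2}e|^3$. Also $\sum_ek_e|e_i|^3\le C\ell(a_i+|\nu_t|^2+\ell)$ for each coordinate $i$. Therefore
\[
\|j_4\|_*\le C\ell\sum_i\frac{\sum_ek_e|e_i|^3}{\Sigma_{ii}^{3/2}}\le C\sum_i\frac{\ell^2a_i}{((h-t)a_i+\ell^2)^{3/2}}+C\Big(\frac{|\nu_t|^2}\ell+1\Big).
\]
Each term of the last sum has integral at most $2\ell$ over $[0,h]$. Since $h=\ell$ and $E|\nu_t|^4\le Ch^2$, we obtain $\int_0^h(E\|j\|_*^2)^{1/2}dt\le Ch$. Inequality (\ref{BB}) completes the proof.
\end{proof}

\begin{lemma}\label{scheme sub}
Let $\uu$ be bounded on $\Pi$, with $S\uu\ge0$ on $\Pi\times V$. If $h=\ell$ satisfies (\ref{size}), then $\uu$ is an $h$-subsolution, with $C_0$ independent of $\ell$ and of the scheme.
\end{lemma}
\begin{proof}
Fix $(y,r,z,v)$. By (\ref{linear}), there are $c(x)\in[\alpha,L]$ and $|\theta(x)|\le\beta$ such that, for all $x\in\Pi$,
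\[
\sum_eq_e^{\theta(x)}\Delta_e\uu(x)-c(x)(\uu(x)-r)+f(x,r,z,v)-z\theta(x)\ge0.
\]
Let $X$ and $\xi$ be as in Lemma \ref{CLT}. Dynkin's formula gives (\ref{dynkin}) with $c_t=c(X_t)$ and $\theta_t=\theta(X_t)$. By $(H_5)$, the vector $R'$ differs from the centered vector $N_h-\sigma(y,v)\xi$ by at most $Lh^{3/2}$. We conclude by Lemmas \ref{CLT} and \ref{criterion}.
\end{proof}

We can now prove our second main result.

\begin{theorem}\label{scheme theorem}
Suppose $(H_1)$-$(H_5)$. There is a constant $C$, independent of $\ell$, $\Pi$ and the weights, such that
\[
|u^\ell(x)-u(x)|\le C\sqrt\ell,\qquad x\in\Pi\cap D.
\]
\end{theorem}
\begin{proof}
Comparison with constants shows that $u$ and $u^\ell$ are uniformly bounded. So we may assume that $h:=\ell$ is small. Let $\phi_\pm$ be given by Lemma \ref{barrier lemma}, and let $\overline\phi=\max\{\phi_-,\phi_+\}$. By the $C^3$ form of (\ref{consistency}), $S\phi_-\ge0$ on $\Pi\times V$ and $S\phi_+\le0$ on $(\Pi\cap D)\times V$. Moreover, $|\phi_\pm-g|\le C\ell$ on $\partial_\ell D$. Lemma \ref{discrete comparison} gives $u^\ell\le\overline\phi+C\ell$ on $\Pi$.

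Put $\uu=\max\{u^\ell,\phi_-\}$ on $\Pi$. If $\uu(x)=\phi_-(x)$, then monotonicity gives $S\uu(x,v)\ge S\phi_-(x,v)\ge0$. Otherwise $x\in D$, because $\phi_-\ge g$ outside $D$, and then $S\uu(x,v)\ge Su^\ell(x,v)\ge0$. By Lemma \ref{scheme sub}, $\uu$ is an $h$-subsolution. We enlarge $M$ so that $|\uu|\le M$, and apply Theorem \ref{regularization} with the majorant $\overline\phi+C\ell$. Together with (\ref{verification}), this yields
\[
u^\ell\le\uu\le w+C\sqrt\ell\le u+C'\sqrt\ell\quad\text{on }\Pi\cap D.
\]

For the opposite inequality, let $w$ now be the function in (\ref{sandwich}), again with $h=\ell$. By (\ref{w1}) and (\ref{consistency}), $Sw\ge-C\sqrt\ell$ on $\Pi\times V$. By (\ref{w2}), $w\le g+C\sqrt\ell$ on $\partial_\ell D$. Hence (\ref{sandwich}) and Lemma \ref{discrete comparison} give
\[
u\le w+C\sqrt\ell\le u^\ell+C'\sqrt\ell\quad\text{on }\Pi\cap D.
\]
\end{proof}

In particular, the finite difference schemes of Remark \ref{examples} (i) converge with order $\Delta x^{1/2}$. For every $\sigma$, the value function is also the uniform limit of the monotone and consistent schemes of Remark \ref{examples} (ii). By the argument of \cite{BS} it is therefore a viscosity solution of (\ref{HJB}) in the degenerate case as well. It takes the boundary values because $\phi_-\le u\le\phi_+$.

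\begin{remark}
The exponent in Theorem \ref{scheme theorem} is optimal, as is already known for first order equations. Let $D=\R$, $b=\sigma=0$ and $f=-y+\min\{|x|,1\}$, so that $u(0)=0$. On $\Pi=\ell\mathbb Z$ take the Lax-Friedrichs weights $q_{\pm\ell}=1/(2\ell)$. Then $u^\ell(0)=E\min\{|\chi|,1\}$, where $\chi$ is the position of the chain at an independent exponential time of mean one. Since $E\chi^2=\ell$ and $E\chi^4\le7\ell^2$, the Paley-Zygmund inequality gives $u^\ell(0)\ge c\sqrt\ell$ with $c>0$.
\end{remark}

\end{document}
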